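\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\parskip \medskipamount
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal C}
\newcommand{\Ci}{\mathcal C_\infty}
\newcommand{\hh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Finite clusters of the slightly supercritical FK-Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the finite clusters of the FK-Ising model on $\Z^d$, $d\ge5$, as $\beta$ decreases to $\beta_c$. For $d\ge 6$ we show that, up to logarithmic factors, their correlation length is $(\beta-\beta_c)^{-1/4}$ and their mean size is $(\beta-\beta_c)^{-1/2}$. This confirms on $\Z^d$ the exponents predicted in 1999 by Chayes, Coniglio, Machta and Shtengel. In dimension five we show that the exponents are $1/3$ and $2/3$ instead. The proof views the infinite cluster as a field of obstacles. Its main step is a decay estimate for Ising correlations among obstacles, which rests on a version of Lawler's last passage identity for the non-Markovian backbone of the Ising model.
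\newline
MSC 2020 \emph{subject classifications.} 60K35; 82B20; 82B27.
\end{abstract}

\tableofcontents

\section{Introduction}
On a finite graph, the FK-Ising model at inverse temperature $\beta$ is the random set $\omega$ of open edges with law proportional to $(e^{2\beta}-1)^{|\omega|}2^{k(\omega)}$, where $k(\omega)$ counts the clusters. Let $\phi_\beta$ be its limit on $\Z^d$ with wired boundary conditions. We write $\C$ for the cluster of the origin and $\Ci$ for the set of vertices that lie in an infinite cluster. Giving the spin $+1$ to $\Ci$, and independent uniform spins to the finite clusters, produces the plus state $\langle\cdot\rangle^+$ of the Ising model. In particular
$$m=\phi_\beta(0\in\Ci)$$
is the spontaneous magnetization, which is positive exactly when $\beta>\beta_c$.

We are interested in the finite clusters when $\beta$ is slightly above $\beta_c$. Throughout,
$$\eps=\beta-\beta_c>0,\qquad K=\log(1/\eps).$$
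The two-point function, the mean size and the correlation length of the finite clusters are
$$\tau(x)=\phi_\beta(0\lr x,\ |\C|<\infty),\qquad \chi=\sum_{x\in\Z^d}\tau(x),\qquad \frac1\xi=\lim_{n\to\infty}-\frac1n\log\tau(ne_1).$$

Chayes, Coniglio, Machta and Shtengel~\cite{CCMS99} studied these quantities on mean-field graphs. They found the exponent $1/2$ for $\chi$ and $1/4$ for $\xi$. These are half the mean-field exponents of the spin susceptibility and of the spin correlation length, so the low temperature phase should have two diverging lengths. From these values they inferred that the upper critical dimension of the FK-Ising model is six, not four. See~\cite{FZD23,WJ24} for later work in physics. Van Engelenburg, Garban, Panis and Severo~\cite{EGPS25} established the special role of dimension six through the one-arm probability \emph{at} $\beta_c$. They mention the computation of the exponent of $\xi$ for $d>6$ as a question left open. For each fixed $\beta>\beta_c$ one knows that $\xi<\infty$, see~\cite{P96,B05,DGR20}, but we know of no determination of either exponent in any dimension $d\ge3$.

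Our main result gives both exponents for all $d\ge5$. Set
$$\nu=\tfrac13\quad\text{if }d=5,\qquad \nu=\tfrac14\quad\text{if }d\ge6.$$

\begin{thm}\label{main}
Assume $d\ge5$. There are $c,C>0$ such that for all $\eps$ small enough,
$$cK^{-8}\eps^{-\nu}\le\xi\le CK\eps^{-\nu},\qquad cK^{-14}\eps^{-2\nu}\le\chi\le CK^{6}\eps^{-2\nu}.$$
If $d\ge6$, the lower bounds improve to $\xi\ge cK^{-1}\eps^{-1/4}$ and $\chi\ge c\eps^{-1/2}$.
\end{thm}

Since $m$ is of order $\eps^{1/2}$, the hyperscaling relation $m^2\xi^d=\chi\cdot\eps^{o(1)}$ therefore holds for $d=5,6$ and fails for $d>6$. The five-dimensional length $m^{-2/3}$ is the analogue of the length found in low dimensions for the metric graph Gaussian free field in~\cite{DPR23}, with $m$ playing the role of the level.

We do not determine the correct powers of $K$. Probably none is needed when $d\ne6$, while the results of~\cite{G26} on the free field suggest that one is really present when $d=6$. Our method does not cover $d=4$, because it needs $\xi$ to be much smaller than $\eps^{-1/2}$.

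Most of the work goes into the upper bounds. They come from the following estimate on the radius, where $B(x,n)$ is the box of radius $n$ around $x$.

\begin{thm}\label{radius}
Assume $d\ge5$. There is $c>0$ such that for $\eps$ small enough and all $n\ge2K^3\eps^{-\nu}$,
$$\phi_\beta\big(0\lr\partial B(0,n),\ |\C|<\infty\big)\le\exp\big(-c\,n\,\eps^{\nu}/K\big).$$
\end{thm}

On shorter distances the finite clusters look critical.

\begin{prop}\label{short}
Assume $d\ge5$. There are $c,C>0$ such that for $\eps$ small enough, $\tau(x)\le C(1+|x|)^{2-d}$ for all $x$, and $\tau(x)\ge c(1+|x|)^{2-d}$ whenever
$$|x|\le c\eps^{-1/4}\quad(d\ge6),\qquad |x|\le cK^{-7}\eps^{-1/3}\quad(d=5).$$
\end{prop}

The starting point of the proof is Schapira's work~\cite{S23} on the branching capacity of a random walk range. There, Lawler's identity~\cite{L91} is extended to a process with no Markov property. A last passage decomposition is summed over the position of the root. This shows that an escape probability is the inverse of a sum of Green's functions, and it then remains to control that sum.

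We follow this plan. Given $\Ci$, the finite clusters come from an Ising model on the complement of $\Ci$. One expects the obstacle $\Ci$ to create a squared mass $m/U$, where $U$ is the Green's function summed over $\Ci$ near one of its points. We show that at scale $r$, and up to logarithms, $U$ is at most $1$ if $d\ge6$ and at most $\sqrt r$ if $d=5$. Solving $r^{-2}=m/U$ gives $r=\eps^{-\nu}$.

The difficulty is that Ising correlations are not the Green's function of a Markov chain. They could a priori be much smaller on the obstacles than elsewhere, and the obstacles would then have little effect. A last passage inequality for the backbone, summed along the backbone (Lemma~\ref{lawler}), rules this out. That lemma is a kind of reversed Simon--Lieb inequality. Such a reversal was obtained for Bernoulli percolation in~\cite{PS26}, and the way the bubble diagram enters is reminiscent of~\cite{AG83}. We also borrow a differential inequality argument from~\cite{A82} and a coarse graining scheme from~\cite{GRS22}.

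Section~\ref{sec.prelim} gathers the known inputs, and proves the last passage inequality and a triangle inequality for covariances. Theorem~\ref{radius} is proved in Section~\ref{sec.radius}. Proposition~\ref{short} and Theorem~\ref{main} are proved in Section~\ref{sec.lower}.

\section{Preliminaries}\label{sec.prelim}

\subsection{Notation}
From now on $d\ge5$ and $\eps$ is small. We write $|x|$ for the sup norm, and $\partial B(x,n)$ for the set of points at distance exactly $n$ from $x$. The relation $f\lesssim f'$ means $f\le Cf'$, and $f\asymp f'$ means that both inequalities hold. Constants depend only on $d$ unless we say otherwise. The function $g(x)=(1+|x|)^{2-d}$ satisfies $\sum_xg(x)^2<\infty$ and
\begin{equation}\label{g}
g*g(x)\lesssim(1+|x|)^2g(x),\qquad g(x)g(y)\lesssim g(x+y)\big(g(x)+g(y)\big).
\end{equation}

A \emph{network} $H$ is a subgraph of $\Z^d$ with weights $t_e=\tanh J_e\in[0,1)$ on its edges. Its Ising measure $\langle\cdot\rangle_H$ is proportional to $\prod_e(1+t_e\sigma_e)$, where $\sigma_e=\sigma_a\sigma_b$ for $e=\{a,b\}$. On infinite networks we take the limit with free boundary conditions. We write $G_H(x,y)=\langle\sigma_x\sigma_y\rangle_H$, and a semicolon denotes a covariance. The network $H\setminus E$ is $H$ with the edges of $E$ deleted.

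For $D\subset\Z^d$, let $G_{\beta,D}$ be the two-point function of the graph induced on $D$ at inverse temperature $\beta$, extended by zero outside $D$. Put $t_c=\tanh\beta_c$. We write $G$ for the two-point function of $\Z^d$ with weights $t_c$, and $G^{(q)}$ for the one with weights $(1-q)t_c$.

\subsection{Known facts}
General references are~\cite{DC17,Gr06}. By Griffiths' inequalities, correlations are nonnegative and increase with the weights. Moreover $G_H(x,z)\ge G_H(x,y)G_H(y,z)$, and $G_H(a,b)\ge t_e$ for $e=\{a,b\}$. The Lebowitz inequality~\cite{Leb74} and Aizenman's tree bound~\cite{A82} state that
\begin{multline}\label{tree}
0\le G_H(x,a)G_H(y,b)+G_H(x,b)G_H(y,a)-\langle\sigma_x\sigma_y;\sigma_a\sigma_b\rangle_H\\
\le2\sum_wG_H(x,w)G_H(y,w)G_H(a,w)G_H(b,w).
\end{multline}
By the infrared bound and the work of Duminil-Copin and Panis~\cite[Theorem 1.4 and Remark 1.7]{DP24}, for $0<q\le1/2$,
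\begin{equation}\label{twopoint}
G(x,y)\asymp g(x-y),\qquad G^{(q)}(x,y)\lesssim g(x-y)\,e^{-c\sqrt q\,|x-y|}.
\end{equation}
By~\cite{ABF87,AF86},
\begin{equation}\label{mag}
m\asymp\eps^{1/2}.
\end{equation}

Given $\Ci$, the configuration on the graph induced on $\Z^d\setminus\Ci$ satisfies the Gibbs property and has no infinite cluster. It therefore follows the free FK-Ising measure of that graph, and
\begin{equation}\label{markov}
\tau(x)=\phi_\beta\big[G_{\beta,\Z^d\setminus\Ci}(0,x)\big].
\end{equation}
The function inside the expectation is decreasing in $\omega$. So the Griffiths and FKG inequalities give $\tau(x+y)\ge\tau(x)\tau(y)$. Hence the limit defining $\xi$ exists, and
\begin{equation}\label{fekete}
\tau(ne_1)\le e^{-n/\xi}\quad\text{for all }n\ge1.
\end{equation}

For $O\subset\Z^d$, consider the FK-Ising measure at $\beta$ on $B(z,R)\setminus O$, with the vertices of $\partial B(z,R)$ wired together. Let $\vartheta(z,R,O)$ be the probability that $z$ is connected to $\partial B(z,R)$, taken to be $0$ if $z\in O$. It is also the mean spin at $z$ when the spins on $\partial B(z,R)\setminus O$ are fixed to $+1$. The Simon--Lieb inequality gives
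\begin{equation}\label{simon}
\vartheta(z,R,O)\le2d\sum_{y\in\partial B(z,R)}G_{\beta,B(z,R)\setminus O}(z,y).
\end{equation}

\subsection{Gaussian domination for the infinite cluster}
For finitely supported $f:\Z^d\to\mathbb R$, let $\mathcal E(f)=\sum_{x,y}|f(x)|\,g(x-y)\,|f(y)|$.

\begin{lem}\label{gauss}
There is $C>0$ such that for every such $f$,
$$\phi_\beta\Big[\exp\sum_xf(x)\big(\one_{\Ci}(x)-m\big)\Big]\le\Big\langle\exp\sum_xf(x)(\sigma_x-m)\Big\rangle^+\le e^{C\mathcal E(f)}.$$
\end{lem}
\begin{proof}
The conditional mean of $\sigma_x$ given $\omega$ is $\one_{\Ci}(x)$, so the first inequality is Jensen's.

For the second, recall the Gaussian domination bound of~\cite{FSS76}. On an even torus, in any constant external field, and for $f$ of sum zero, the exponential moment of $\sum_xf(x)\sigma_x$ is at most $\exp\big(\frac1{2\beta}(f,(-\Delta)^{-1}f)\big)$. Let the torus grow in a positive field, and then let the field decrease to zero. This gives the same bound for $\langle\cdot\rangle^+$. For general $f$, apply it to $f-(\sum f)\one_{B(0,n)}/|B(0,n)|$ and let $n\to\infty$. The average spin in $B(0,n)$ tends to $m$ in probability. The quadratic form tends to $(f,(-\Delta)^{-1}f)\lesssim\mathcal E(f)$.
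\end{proof}

\subsection{The backbone}
We recall the backbone expansion of~\cite{A82} in a form suited to our purpose. Let $H$ be a finite network with $G_H(x,y)>0$. Under $\P_H^{xy}$, let $\eta$ be a random set of edges whose vertices of odd degree form the set $\{x\}\triangle\{y\}$, with law proportional to $\prod_{e\in\eta}t_e$.

Fix an ordering of the edges of $\Z^d$, and explore $\eta$ as follows. Start with $X_0=x$ and $E_0=\emptyset$. Suppose that some edge of $H$ at $X_j$ is not in $E_j$. Add the first such edge to $E_j$ to obtain $E_{j+1}$. If this edge is in $\eta$, cross it and call $X_{j+1}$ its other endpoint. Otherwise set $X_{j+1}=X_j$. When no such edge is left, stop and set $N=j$. By parity, $X_N=y$. The crossed edges form the \emph{backbone} $\gamma$.

A \emph{history} $\hh$ from $x$ is a possible record of the first $n$ steps, for some $n\ge0$. This notion depends neither on $y$ nor on the weights. We write $|\hh|=n$, and denote by $X(\hh)$, $E(\hh)$ and $\gamma(\hh)$ its endpoint, its examined edges and its crossed edges. The notation $\hh:x\to w$ means that $X(\hh)=w$. The history is \emph{complete} if the procedure stops there. Define
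$$\rho_H(\hh)=\prod_{e\in\gamma(\hh)}t_e\ \Big/\ \Big\langle\prod_{e\in E(\hh)}(1+t_e\sigma_e)\Big\rangle_{H\setminus E(\hh)}.$$
The denominator is the ratio of the partition functions of $H$ and $H\setminus E(\hh)$. So the high temperature expansion gives
\begin{equation}\label{history}
G_H(x,y)\,\P_H^{xy}(\text{the exploration starts with }\hh)=\rho_H(\hh)\,G_{H\setminus E(\hh)}(X(\hh),y).
\end{equation}
For the same reason, $\rho_H(\hh\hh')=\rho_H(\hh)\rho_{H\setminus E(\hh)}(\hh')$ for concatenations.

\begin{lem}\label{backbone}
The following properties hold.
\begin{enumerate}
\item[(i)] The complete histories $\hh:x\to w$ have total weight $G_H(x,w)$. All histories $\hh:x\to w$ together have weight at most $(2d+1)G_H(x,w)$.
\item[(ii)] For all $w_1,\dots,w_p$,
\begin{multline*}
G_H(x,y)\,\E_H^{xy}\big[\#\{j_1<\dots<j_p:X_{j_i}=w_i\text{ for all }i\}\big]\\
\le(2d+1)^p\,G_H(x,w_1)G_H(w_1,w_2)\cdots G_H(w_p,y).
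\end{multline*}
\item[(iii)] If $H'$ has the same graph as $H$ and weights $t'_e\le t_e$, then
$$\rho_{H'}(\hh)\ge\rho_H(\hh)\prod_{e\in\gamma(\hh)}(t'_e/t_e),$$
with the convention $0/0=1$.
\item[(iv)] If the weights of $H$ are at most $t_c$, then
$$\sum_{\hh:x\to w}\rho_H(\hh)(1-q)^{|\hh|}\le(2d+1)\,G^{(q)}(x,w).$$
\end{enumerate}
\end{lem}
\begin{proof}
For (i), sum~\eqref{history} with $y=w$, and note that $X_j=w$ for at most $2d+1$ values of $j$. For (ii), cut the history at the times $j_i$, and use (i) and monotonicity in the network. The denominator of $\rho_H$ increases with the weights, which gives (iii). Finally (iv) follows from (i) and (iii) with $t'_e=(1-q)t_e$.
\end{proof}

When the weights are at most $t_c$, property (ii) gives
\begin{equation}\label{length}
\E_H^{xy}[N+1]\lesssim g*g(x-y)/G_H(x,y).
\end{equation}
So $N$ is tight along an exhaustion, and everything above extends to infinite networks with weights at most $t_c$. We write $\P^{xy}$ for the critical network on $\Z^d$. By~\eqref{g} and~\eqref{twopoint}, $\E^{xy}[N+1]\lesssim(1+|x-y|)^2$.

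\subsection{Lawler's inequality for the backbone}
For a random walk, a path started in a set can be split at its last visit to that set. The first bound below is a substitute for this decomposition. The second is obtained by summing over the cutting point, as in the proof of Lawler's identity in~\cite{S23}.

\begin{lem}\label{lawler}
Let $H$ be a network with weights at most $t_c$. For any history of length $n$ ending at $w$, and any $y$,
\begin{equation}\label{lastpassage}
G_H(w,y)\lesssim\sum_{j=0}^ng(w-X_j)\,G_{H\setminus E_j}(X_j,y).
\end{equation}
Consequently, for all $x,y$ and $q\in(0,1)$, summing over the histories from $x$,
\begin{equation}\label{lawlerineq}
q\sum_{\hh}\rho_H(\hh)(1-q)^{|\hh|}\,G_H(X(\hh),y)\lesssim G_H(x,y).
\end{equation}
\end{lem}
\begin{proof}
Delete the examined edges one at a time. Let $H_j=H\setminus E_j$, and let $e=\{X_j,X'\}$ be the next examined edge. Integrate the Lebowitz inequality in the coupling of $e$, and use $J_e\lesssim t_e$. This gives
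\begin{align*}
G_{H_j}(w,y)-G_{H_{j+1}}(w,y)&\lesssim t_e\big[G(w,X_j)G_{H_j}(X',y)+G(w,X')G_{H_j}(X_j,y)\big]\\
&\lesssim g(w-X_j)\,G_{H_j}(X_j,y),
\end{align*}
because $t_eG_{H_j}(X',y)\le G_{H_j}(X_j,y)$. Sum over $j<n$. The remainder $G_{H_n}(w,y)$ is the term $j=n$ of~\eqref{lastpassage}, which is thus proved.

Now insert~\eqref{lastpassage} in the left-hand side of~\eqref{lawlerineq}. Write $\hh=\hh'\hh''$ with $|\hh'|=j$, and bound $(1-q)^{|\hh|}$ by $(1-q)^{|\hh'|}$. For fixed $\hh'$, Lemma~\ref{backbone}(i) gives
$$\sum_{\hh''}\rho_{H\setminus E(\hh')}(\hh'')\,g\big(X(\hh'')-X(\hh')\big)\lesssim\sum_zg(z)^2\lesssim1.$$
By~\eqref{history}, the remaining sum is
\begin{multline*}
q\sum_{\hh'}(1-q)^{|\hh'|}\rho_H(\hh')\,G_{H\setminus E(\hh')}(X(\hh'),y)\\
=G_H(x,y)\sum_{j\ge0}q(1-q)^j\,\P_H^{xy}(N\ge j)\le G_H(x,y).\qedhere
\end{multline*}
\end{proof}

\subsection{A triangle inequality for covariances}
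The tree bound gives a useful lower bound on $\langle\sigma_x\sigma_y;\sigma_a\sigma_b\rangle$ only when $a$ and $b$ are far apart. The next lemma transfers such a bound to the edges of a path from $a$ to $b$.

\begin{lem}\label{triangle}
If $e=\{a,b\}$ is an edge of $H$ with $t_e>0$, then for all $x,y,z$,
$$\langle\sigma_x\sigma_y;\sigma_a\sigma_z\rangle_H\le\langle\sigma_x\sigma_y;\sigma_a\sigma_b\rangle_H+t_e^{-1}\langle\sigma_x\sigma_y;\sigma_b\sigma_z\rangle_H.$$
\end{lem}
\begin{proof}
We may assume that $H$ is finite. We use random currents and the switching lemma~\cite{A82,DC17}. Consider the pairs of currents $(n_1,n_2)$ such that $n_1$ has sources $\{x\}\triangle\{y\}\triangle\{a\}\triangle\{z\}$ and $n_2$ has none. Let $P(a,z)$ be the total weight of those for which, in $n_1+n_2$, one has $x\lr a$ and $x\not\lr y$. We normalize it by the square of the weight of the sourceless currents. For these pairs, parity forces $z\lr y$. The switching lemma gives
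$$\langle\sigma_x\sigma_y;\sigma_a\sigma_z\rangle_H=P(a,z)+P(z,a).$$
Exchanging $x$ and $y$ exchanges the two terms. So it suffices to prove that $P(a,z)\le P(a,b)+t_e^{-1}P(b,z)$.

First take the pairs with $b\not\lr y$. Fix the cluster of $y$ and the currents on the edges touching it, and let $H'$ be the network left after deleting this cluster. It contains $e$. Summing over the currents on $H'$ produces the factor $G_{H'}(x,a)\le t_e^{-1}G_{H'}(x,b)$. These pairs therefore contribute at most $t_e^{-1}P(b,z)$.

For the pairs with $b\lr y$, fix instead the cluster of $x$, and let $H''$ be the remaining network. By the switching lemma, the currents on $H''$ produce the factor $G_{H''}(z,b)G_{H''}(b,y)\le G_{H''}(b,y)$. These pairs contribute at most $P(a,b)$.
\end{proof}

\section{Proof of Theorem~\ref{radius}}\label{sec.radius}

\subsection{Decay of correlations among obstacles}
The cubes $rz+\{0,\dots,r-1\}^d$, for $z\in\Z^d$, are called \emph{$r$-blocks}. We say that $O\subset\Z^d$ is \emph{$(r,A,\alpha)$-thick} if all its connected components are infinite, and if every $r$-block $Q$ carries a nonnegative measure $\mu_Q$, supported on $O\cap Q$, such that
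$$\sum_a\mu_Q(a)=r^{d-2},\qquad\sup g*\mu_Q\le A,\qquad\max\mu_Q\le\alpha.$$
The first two conditions say that $O\cap Q$ has Newtonian capacity comparable to that of $Q$.

\begin{prop}\label{obstacle}
For every $A\ge1$ there are $\alpha,c,C>0$ with the following property. If $O$ is $(r,A,\alpha)$-thick and $\eps\le c/r^2$, then for all $z\in\Z^d$ and $R\ge r$,
$$\vartheta(z,R,O)\le CR^de^{-cR/r}.$$
\end{prop}

We prove this in Section~\ref{sec.obstacle}, after showing how it implies the theorem.

\subsection{The Green's function summed over the infinite cluster}
In this subsection and the next two, we set
$$r=\lceil K\eps^{-\nu}\rceil,\qquad R=\lceil K^2\rceil\,r.$$
Note that $\log R\asymp K$ and that $\eps r^2\to0$. A cube $Q$ with $s^d$ vertices is \emph{deviant} if
$$\big|\,|\Ci\cap Q|-ms^d\,\big|>Ks^{(d+2)/2}.$$
A point $z$ is \emph{good} if $B(z,2R)$ contains no deviant cube with $s\le r$. Otherwise it is \emph{bad}.

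\begin{lem}\label{good}
If $z$ is good, then $\vartheta(z,R,\Ci)\le e^{-cK^2}$.
\end{lem}
\begin{proof}
By~\eqref{mag}, we have $mr^2\gtrsim K^2$ and $mr^{(d-2)/2}\gtrsim K^{3/2}$. Let $Q$ be an $r$-block meeting $B(z,R)$. It is not deviant, so $|\Ci\cap Q|\ge mr^d/2$.

For any $v$ and $s$, the set $Q\cap B(v,s)$ lies in a subcube of $Q$ of side $\min(r,2s+1)$. Summing over dyadic $s$, we get
$$U(v):=\sum_{a\in\Ci\cap Q}g(v-a)\lesssim\sum_{s\le r\text{ dyadic}}\big(ms^2+Ks^{(6-d)/2}\big)\lesssim mr^2.$$
Indeed, the second terms add up to $O(K\sqrt r)$ if $d=5$, and to $O(K^2)$ if $d\ge6$.

Let $\mu_Q$ be the uniform measure on $\Ci\cap Q$ with total mass $r^{d-2}$. Its atoms are at most $2/(mr^2)\lesssim K^{-2}$, and so $g*\mu_Q\lesssim1$. Let $O$ be the union of $\Ci$ and of all the $r$-blocks that do not meet $B(z,R)$. On those blocks we take $\mu_Q$ constant equal to $r^{-2}$. Then $O$ is $(r,A,CK^{-2})$-thick, with $A$ depending only on $d$. Since $O$ agrees with $\Ci$ in $B(z,R)$, Proposition~\ref{obstacle} concludes the proof.
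\end{proof}

\subsection{Coarse graining}
The following construction is a variant of the one in~\cite{GRS22}. Let
$$L_0=R,\qquad L_j=2L_{j-1}+\lceil5\cdot2^jR/j^2\rceil,$$
so that $L_j\asymp2^jR$.

\begin{lem}\label{coarse}
For each $j\ge0$ there is a family $\mathcal A_j$ of at most $\exp(CK2^j)$ sets, each with $2^j$ points, such that:
\begin{enumerate}
\item[(i)] For $S\in\mathcal A_j$, the boxes $B_z=B(z,2R)$, $z\in S$, are disjoint. Moreover, for each $z\in S$,
$$\sum_{z'\in S\setminus\{z\}}\big(R/{\rm dist}(B_z,B_{z'})\big)^{d-2}\lesssim1.$$
\item[(ii)] For every path from $0$ to $\partial B(0,L_j)$, there is $S\in\mathcal A_j$ such that each $z\in S$ is joined to $\partial B(z,R)$ by a piece of this path.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal A_0(x)=\{\{x\}\}$. Let $\mathcal A_j(x)$ consist of the sets $S\cup S'$ contained in $B(x,L_j)$, where $S\in\mathcal A_{j-1}(x)$ and $S'\in\mathcal A_{j-1}(x')$ for some $x'\in\partial B(x,L_j)$. Put $\mathcal A_j=\mathcal A_j(0)$. Then $|\mathcal A_j|\le CL_j^d|\mathcal A_{j-1}|^2$, which gives the bound on the cardinality.

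In the recursion, $S$ and $S'$ are at distance at least $L_j-2L_{j-1}\ge5\cdot2^jR/j^2\ge40R/9$. So the sum in (i) is at most $C\sum_{i\ge1}2^i(i^22^{-i})^{d-2}$, which is finite.

For (ii), stop a path started at $x$ at its first point $x'$ in $\partial B(x,L_j)$. Apply the induction hypothesis to the stopped path, which starts at $x$, and to its time reversal, which starts at $x'$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{radius}]
Let $n\ge R$, and choose $j$ with $L_j\le n<L_{j+1}$. Suppose that $\C$ is finite and reaches $\partial B(0,n)$. Then for some $S\in\mathcal A_j$, every $z\in S$ is joined to $\partial B(z,R)$ by an open path in $B(z,R)\setminus\Ci$. Fix $S$, and put $k=\lceil2^j/2\rceil$. Either $S$ has $k$ good points, or it has $k$ bad points.

In the first case, condition on $\Ci$. Given the edges outside $B(z,R)$, the connection at $z$ has probability at most $\vartheta(z,R,\Ci)$, by comparison of boundary conditions. The boxes are disjoint, so by Lemma~\ref{good} this case contributes at most $e^{-cK^2k}$.

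In the second case, choose $k$ bad points. For each of them choose a deviant cube $Q_i$, of side $s_i\le r$, and the sign $\theta_i$ of its deviation. There are at most $e^{CKk}$ choices. For a fixed choice, let
$$f=\sum_{i=1}^k\theta_i\,s_i^{-(d+2)/2}\,\one_{Q_i}.$$
The event under consideration implies that $\sum_xf(x)(\one_{\Ci}(x)-m)\ge Kk$. Each diagonal term of $\mathcal E(f)$ is bounded. The $i$-th summand of $f$ has $\ell^1$ norm at most $R^{(d-2)/2}$, so Lemma~\ref{coarse}(i) controls the cross terms. Hence $\mathcal E(f)\lesssim k$. By Lemma~\ref{gauss} and Chernoff's bound, the event has probability at most $e^{-cK^2k}$.

Summing over all the choices and over $S$, we obtain the bound $\exp(-cK^22^j)$ for $\eps$ small. This proves the theorem, because $K^22^j\gtrsim n/r$.
\end{proof}

\subsection{Proof of Proposition~\ref{obstacle}}\label{sec.obstacle}
We weaken the couplings inside $O$ gradually, and derive a differential inequality for the two-point function viewed as a quadratic form.

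Let $\ell$ be a large integer, chosen in Step 3, and set $\alpha=\ell^{-d}$. Thickness forces $r^{d-2}\le\alpha r^d$, so $r\ge\ell$. Put $\mu=\sum_Q\mu_Q$. For each $a\in O$, choose a self-avoiding path $\pi_a$ in $O\cap B(a,\ell)$ from $a$ to a point $a'\in\partial B(a,\ell)$. Define
$$V(e)=\kappa\sum_a\mu(a)\one\{e\in\pi_a\},$$
where $\kappa=\kappa(\ell,A)>0$ is small enough that $V\le1/2$ and that~\eqref{smallV} below holds.

For $s\in[0,1]$, let $H_s$ be the network on $\Z^d$ with couplings $J_e=\beta_c(1-sV(e))$, and let $G_s=G_{H_s}$. By concavity of $\tanh$, its weights lie between $(1-V(e))t_c$ and $t_c$. Fix a finitely supported $\psi\ge0$ with $\|\psi\|=1$, where $\|\cdot\|$ is the $\ell^2$ norm. Set
$$u=G_s\psi,\qquad F(s)=\sum_x\psi(x)u(x).$$
Then $F(s)\le\|u\|<\infty$, since $g\in\ell^2$. Let $\bar u$ be the function that equals, on each $r$-block $Q$, the average $\bar u(Q)$ of $u$ over $Q$. Finally set $q=r^{-2}$. In Steps 1 to 3, the constants do not depend on $\ell$ or $A$ unless indicated.

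\medskip\noindent\emph{Step 1: a mean value inequality.} We claim that
\begin{equation}\label{meanvalue}
u(x)\ge c_1\bar u(Q)\qquad\text{whenever }{\rm dist}(x,Q)\le r.
\end{equation}
Let $v\in Q$. By Lemma~\ref{backbone}(ii),
\begin{equation}\label{smallV}
\E^{xv}\Big[\sum_{e\in\gamma}V(e)\Big]\le C(\ell)\,\kappa\sum_a\mu(a)\frac{g(x-a)g(a-v)}{g(x-v)}\le C(\ell)\,\kappa A\le1.
\end{equation}
For the middle inequality, the blocks within distance $10r$ of $x$ contribute $O(A)$ by~\eqref{g}. The other blocks contribute $O(\sum_ii^{d-1}i^{4-2d})=O(1)$.

We also have $q\,\E^{xv}[N]\lesssim1$. So Lemma~\ref{backbone}(iii), applied to the complete histories, and Jensen's inequality give
$$\sum_{\hh:x\to v}\rho_{H_s}(\hh)(1-q)^{|\hh|}\ge G(x,v)\,\E^{xv}\Big[(1-q)^N\prod_{e\in\gamma}(1-V(e))\Big]\gtrsim r^{2-d}.$$
Inserting this in~\eqref{lawlerineq} yields $G_s(x,y)\gtrsim r^{-d}\sum_{v\in Q}G_s(v,y)$ for every $y$. This implies~\eqref{meanvalue}.

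\medskip\noindent\emph{Step 2: an inequality in the other direction.} Write $1=(1-q)^{N+1}+\sum_{j=0}^Nq(1-q)^j$, and take expectations under $\P^{xy}_{H_s}$. By~\eqref{history} and Lemma~\ref{backbone}(iv),
$$G_s(x,y)\lesssim G^{(q)}(x,y)+q\sum_wG^{(q)}(x,w)G_s(w,y).$$
Let $k(z)=r^{-2}g(z)e^{-c|z|/r}$, with $c$ as in~\eqref{twopoint}. Then $\|k\|_1\lesssim1$, and
\begin{equation}\label{upper}
u\lesssim k*(u+r^2\psi).
\end{equation}
The restriction of $k$ to $\{|z|\le\delta r\}$ has $\ell^1$ norm $O(\delta^2+r^{-2})$. Outside this set, $k(z)\lesssim\delta^{2-d}r^{-d}e^{-c|z|/r}$, and this bound varies by a bounded factor over a block. Hence
$$\|u\|\le C(\delta^2+r^{-2})\|u\|+C(\delta)\|\bar u\|+Cr^2.$$
Take $\delta$ small, and recall that $r\ge\ell$ is large. We get $\|u\|\lesssim\|\bar u\|+r^2$. So there is a constant $C_0$ such that
\begin{equation}\label{norms}
F(s)\ge C_0r^2\quad\Longrightarrow\quad F(s)\le\|u+r^2\psi\|\lesssim\|\bar u\|.
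\end{equation}

\medskip\noindent\emph{Step 3: the differential inequality.} Let $M=\sum_x\psi(x)\sigma_x$, so that $F(s)=\langle M^2\rangle_{H_s}$. Then
$$-F'(s)=\beta_c\sum_eV(e)\,\langle M^2;\sigma_e\rangle_{H_s}.$$
This formula passes to infinite volume by dominated convergence, thanks to the Lebowitz inequality and $g*\psi\in\ell^2$. Apply Lemma~\ref{triangle} repeatedly along each path $\pi_a$, whose length is at most $(2\ell+1)^d$. Then apply the tree bound~\eqref{tree}. This gives
$$-F'(s)\ge c(\ell)\,\kappa\sum_a\mu(a)\,\langle M^2;\sigma_a\sigma_{a'}\rangle_{H_s}\ge2c(\ell)\,\kappa\,(I_1-I_2),$$
where
$$I_1=\sum_a\mu(a)u(a)u(a'),\qquad I_2=\sum_a\mu(a)\sum_wu(w)^2G(a,w)G(a',w).$$
By~\eqref{meanvalue},
$$I_1\ge c_1^2\sum_Qr^{d-2}\bar u(Q)^2=c_1^2\,r^{-2}\|\bar u\|^2.$$

We now bound $I_2$. Since $|a-a'|=\ell$,
$$G(a,w)G(a',w)\lesssim p(w-a)+p(w-a'),\qquad p(z)=g(z)(\ell+|z|)^{2-d},$$
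and $\|p\|_1\lesssim\ell^{4-d}$. Let $\mu'_Q$ and $\mu'$ be the images of $\mu_Q$ and $\mu$ under $a\mapsto a'$. We have $g*\mu'_Q(v)\lesssim A$ for every $v$. Indeed, the points $a\in B(v,2\ell)$ have total mass $O(\alpha\ell^d)=O(1)$, and $g(v-a')\lesssim g(v-a)$ for the other points. Summing over the blocks and using the exponential decay of $k$, we find that $k*(\mu+\mu')\lesssim Ar^{-2}$.

By~\eqref{upper} and the Cauchy--Schwarz inequality, $u^2\lesssim k*(u+r^2\psi)^2$. Therefore
$$I_2\lesssim\sup\big(k*p*(\mu+\mu')\big)\cdot\|u+r^2\psi\|^2\lesssim A\,\ell^{4-d}\,r^{-2}\,\|u+r^2\psi\|^2.$$
By~\eqref{norms}, we can fix $\ell=\ell(A)$ so large that $I_2\le I_1/2$ whenever $F(s)\ge C_0r^2$. From now on the constants may depend on $A$. We have shown that
$$-F'(s)\ge c\,r^{-2}F(s)^2\qquad\text{as long as }F(s)\ge C_0r^2.$$
As $F$ is non-increasing, it follows that $F(1)\lesssim r^2$.

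\medskip\noindent\emph{Step 4: exponential decay.} Let $D=B(z,R)\setminus O$, and let $H$ be the network induced on $D$ with weights $t_c$. Since $V$ is supported on edges inside $O$, we have $G_H\le G_1$ entrywise. The matrix $G_H$ is symmetric with nonnegative entries, so by Step 3 its operator norm $\lambda$ satisfies $\lambda\lesssim r^2$.

Take $\zeta=c/r^2$ with $(2d+1)\zeta\lambda\le1/2$. Expand $(1+\zeta)^{N+1}$ by the binomial formula and use Lemma~\ref{backbone}(ii). This gives
$$G_H(x,y)\,\E_H^{xy}\big[(1+\zeta)^{N+1}\big]\le\sum_{i\ge0}\big((2d+1)\zeta\big)^i\lambda^{i+1}\le2\lambda.$$
On the other hand, Lemma~\ref{backbone}(iv) and~\eqref{twopoint} give
$$G_H(x,y)\,\E_H^{xy}\big[(1+\zeta)^{-N/2}\big]\lesssim e^{-c|x-y|/r}.$$
If $\eps r^2$ is small enough, then $\tanh\beta\le(1+\zeta)^{1/4}t_c$. By Lemma~\ref{backbone}(i) and (iii), and the Cauchy--Schwarz inequality applied to the last two displays,
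$$G_{\beta,D}(x,y)\le G_H(x,y)\,\E_H^{xy}\big[(1+\zeta)^{N/4}\big]\lesssim r\,e^{-c|x-y|/r}.$$
The proposition now follows from~\eqref{simon}.\qed

\section{Proofs of Proposition~\ref{short} and Theorem~\ref{main}}\label{sec.lower}

\begin{proof}[Proof of Proposition~\ref{short}]
\emph{The upper bound.} By the FKG inequality,
$$\langle\sigma_0;\sigma_x\rangle^+=\tau(x)+\phi_\beta(0,x\in\Ci)-m^2\ge\tau(x).$$
Lemma~\ref{gauss} bounds the variance of the total spin in $B(0,2n)$ by $Cn^{d+2}$. Hence $\sum_{|y|\le n}\langle\sigma_0;\sigma_y\rangle^+\lesssim n^2$. The Messager--Miracle-Sol\'e inequalities give $\langle\sigma_0\sigma_x\rangle^+\le\langle\sigma_0\sigma_y\rangle^+$ when $|x|\ge d|y|$. Together these bounds give $\tau(x)\lesssim g(x)$.

\medskip\noindent\emph{The lower bound for $d\ge6$.} Since $\tau(0)=1-m$, we may assume that $x\ne0$. Apply Lemma~\ref{backbone}(iii) with weight zero on the edges touching a set $O$. This gives
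\begin{equation}\label{avoid}
G_{\beta_c,\Z^d\setminus O}(0,x)\ge G(0,x)\,\P^{0x}(\gamma\text{ does not touch }O).
\end{equation}
Take $O=\Ci$, with $\gamma$ independent of $\Ci$. By~\eqref{markov} and a union bound,
$$\tau(x)\ge G(0,x)\big(1-m\,\E^{0x}[N+1]\big)\ge G(0,x)\big(1-Cm|x|^2\big).$$
We conclude with~\eqref{twopoint} and~\eqref{mag}.

\medskip\noindent\emph{The lower bound for $d=5$.} The union bound is now too crude. We show instead that, in a box of radius almost $\eps^{-1/3}$, the plus state is nearly invariant under a global spin flip. This suffices because a cluster with spin $-1$ is finite. Set
$$s=\lfloor K^{-4}\eps^{-1/6}\rfloor,\qquad r=\lceil K\rceil s^2,\qquad R=\lceil K^2\rceil\,r\asymp K^{-5}\eps^{-1/3}.$$
Let $O=\Z\times(s\Z)^4$. For $n\ge1$ and any $v$,
\begin{equation}\label{lines}
\sum_{a\in O\cap B(v,n)}g(v-a)\lesssim1+n^2/s^4.
\end{equation}
In an $r$-block $Q$, the uniform measure on $O\cap Q$ with mass $r^3$ has atoms $s^4/r^2\le K^{-2}$. By~\eqref{lines} its potential is bounded. So Proposition~\ref{obstacle} gives $\vartheta(w,R,O)\le e^{-cK^2}$ for every $w$.

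Let $W=B(0,R)\cup(O\cap B(0,3R))$. For $w\notin W$, let $m_W(w)$ be the mean spin at $w$ in the plus state of the graph $\Z^5\setminus W$. By Griffiths' inequalities, $m_W(w)\le m$. If $w$ is adjacent to $B(0,R)$, then also $m_W(w)\le\vartheta(w,R,O)\le e^{-cK^2}$. For $a\in W$, put
$$b(a)=\beta\sum_{w\sim a,\ w\notin W}m_W(w).$$
By~\eqref{lines} and~\eqref{mag},
\begin{equation}\label{energy}
\mathcal E(b)\lesssim m^2\,\frac{R^5}{s^4}\cdot\frac{R^2}{s^4}+R^7e^{-cK^2}\lesssim\eps K^{12}R^3\lesssim K^{-3}.
\end{equation}

Write $\P^+$ for the joint law of $\omega$ and the spins. For a spin configuration $\sigma_W$ on $W$, define
$$\Phi(\sigma_W)=\frac12\log\frac{\P^+(\sigma_W)}{\P^+(-\sigma_W)},\qquad Y(\sigma_W)=\sum_{a\in W}b(a)\sigma_a.$$
We claim that both $\Phi$ and $Y-\Phi$ are increasing functions.

To see this, work in a large box with plus boundary conditions. Then $2\Phi=\log Z^+(h)-\log Z^-(h)$. Here $Z^\pm(h)$ is the partition function of the box with $W$ deleted, with $\pm$ boundary conditions, in the field $h_w=\beta\sum_{a\sim w,\,a\in W}\sigma_a$. Consequently
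$$\frac{\partial\Phi}{\partial h_w}=\frac12\big(\langle\sigma_w\rangle^+_h-\langle\sigma_w\rangle^-_h\big)\ge0.$$
The inequality of Ding, Song and Sun~\cite{DSS23} states that, among all real external fields $h$, this difference is largest for $h=0$. There it tends to $m_W(w)$ as the box grows. So changing $\sigma_a$ from $-1$ to $+1$ increases $\Phi$ by an amount between $0$ and $2b(a)$. This is the claim.

We now compare $\Phi$ with $Y$, in the spirit of~\cite{N80}. For every real $\theta$, the FKG and Jensen inequalities give
$$\langle e^{\theta Y}\rangle^+\ge\langle e^{\theta\Phi}\rangle^+\,\langle e^{\theta(Y-\Phi)}\rangle^+\ge\langle e^{\theta\Phi}\rangle^+\,e^{\theta\langle Y-\Phi\rangle^+}.$$
By Lemma~\ref{gauss} and~\eqref{energy}, it follows that
$$\big\langle e^{\theta(\Phi-\langle\Phi\rangle^+)}\big\rangle^+\le e^{C\theta^2K^{-3}}.$$
By the definition of $\Phi$, we have $\langle e^{-2\Phi}\rangle^+=1$. Taking $\theta=-2$ thus shows that $\langle\Phi\rangle^+\lesssim K^{-3}$. Chernoff's bound then gives $\P^+(\Phi>1)\le e^{-cK^3}$.

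Let $0<|x|\le R/K^2$, and let $\mathcal B$ be the event that $0\lr x$ inside $B(0,R)$. Given the spins, the edges joining equal spins are open independently with probability $1-e^{-2\beta}$. So the conditional probability of $\mathcal B$ is an even function of $\sigma_W$. Flipping the spins in $W$, we obtain
\begin{align}
\tau(x)\ge\P^+(\mathcal B,\sigma_0=-1)&=\E^+\big[\one\{\mathcal B,\sigma_0=+1\}\,e^{-2\Phi}\big]\notag\\
&\ge e^{-2}\Big(\tfrac12G_{\beta_c,B(0,R)}(0,x)-e^{-cK^3}\Big).\label{flip}
\end{align}
Here we used that $\P^+(\sigma_0=+1\mid\omega)\ge1/2$, and that $\phi_\beta(\mathcal B)\ge G_{\beta_c,B(0,R)}(0,x)$.

It remains to bound this two-point function from below. Let $n=R^2/K^3$. By~\eqref{length}, $\P^{0x}(N>n)\lesssim1/K$. By~\eqref{history} and Lemma~\ref{backbone}(iv) with $q=1/n$,
$$G(0,x)\,\P^{0x}\big(N\le n,\ \gamma\text{ leaves }B(0,R)\big)\lesssim\sum_{|w|=R+1}G^{(1/n)}(0,w)\lesssim R^4e^{-cK^{3/2}}.$$
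Since $G(0,x)\gtrsim R^{-3}$, the backbone stays in $B(0,R)$ with probability at least $1/2$. By~\eqref{avoid}, $G_{\beta_c,B(0,R)}(0,x)\ge G(0,x)/2$. Then~\eqref{flip} gives $\tau(x)\gtrsim g(x)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{radius} gives $\tau(x)\le\exp(-c|x|\eps^\nu/K)$ for $|x|\ge2K^3\eps^{-\nu}$. Hence $\xi\lesssim K\eps^{-\nu}$, and these points contribute $o(1)$ to $\chi$. By Proposition~\ref{short}, the other points contribute $O(K^6\eps^{-2\nu})$.

For the lower bounds, let $n$ be the integer part of $c\eps^{-1/4}$ if $d\ge6$, and of $cK^{-7}\eps^{-1/3}$ if $d=5$. Proposition~\ref{short} gives $\chi\gtrsim n^2$ and $\tau(ne_1)\gtrsim n^{2-d}$. By~\eqref{fekete}, the second bound implies $\xi\gtrsim n/K$.
\end{proof}

\begin{thebibliography}{CCMS99}

\bibitem[A82]{A82} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II. Comm. Math. Phys. 86 (1982), 1--48.

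\bibitem[ABF87]{ABF87} M. Aizenman, D. J. Barsky, R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. J. Stat. Phys. 47 (1987), 343--374.

\bibitem[AF86]{AF86} M. Aizenman, R. Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. J. Stat. Phys. 44 (1986), 393--454.

\bibitem[AG83]{AG83} M. Aizenman, R. Graham. On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions. Nuclear Phys. B 225 (1983), 261--288.

\bibitem[B05]{B05} T. Bodineau. Slab percolation for the Ising model. Probab. Theory Related Fields 132 (2005), 83--118.

\bibitem[CCMS99]{CCMS99} L. Chayes, A. Coniglio, J. Machta, K. Shtengel. Mean-field theory for percolation models of the Ising type. J. Stat. Phys. 94 (1999), 53--66.

\bibitem[DSS23]{DSS23} J. Ding, J. Song, R. Sun. A new correlation inequality for Ising models with external fields. Probab. Theory Related Fields 186 (2023), 477--492.

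\bibitem[DPR23]{DPR23} A. Drewitz, A. Pr\'evost, P.-F. Rodriguez. Critical exponents for a percolation model on transient graphs. Invent. Math. 232 (2023), 229--299.

\bibitem[DC17]{DC17} H. Duminil-Copin. Lectures on the Ising and Potts models on the hypercubic lattice, arXiv:1707.00520.

\bibitem[DGR20]{DGR20} H. Duminil-Copin, S. Goswami, A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. Comm. Math. Phys. 374 (2020), 891--921.

\bibitem[DP24]{DP24} H. Duminil-Copin, R. Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. Comm. Math. Phys. 406 (2025), arXiv:2404.05700.

\bibitem[EGPS25]{EGPS25} D. van Engelenburg, C. Garban, R. Panis, F. Severo. One-arm exponents of the high-dimensional Ising model, arXiv:2510.23423.

\bibitem[FZD23]{FZD23} S. Fang, Z. Zhou, Y. Deng. Geometric scaling behaviors of the Fortuin-Kasteleyn Ising model in high dimensions, arXiv:2212.08544.

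\bibitem[FSS76]{FSS76} J. Fr\"ohlich, B. Simon, T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. Comm. Math. Phys. 50 (1976), 79--95.

\bibitem[G26]{G26} Y. Gao. Critical one-arm probabilities for metric-graph loop soups in dimensions $d\ge3$, arXiv:2611.06298.

\bibitem[GRS22]{GRS22} S. Goswami, P.-F. Rodriguez, F. Severo. On the radius of Gaussian free field excursion clusters. Ann. Probab. 50 (2022), 1675--1724.

\bibitem[Gr06]{Gr06} G. Grimmett. The random-cluster model. Springer, 2006.

\bibitem[L91]{L91} G. F. Lawler. Intersections of random walks. Birkh\"auser, 1991.

\bibitem[Leb74]{Leb74} J. L. Lebowitz. GHS and other inequalities. Comm. Math. Phys. 35 (1974), 87--92.

\bibitem[N80]{N80} C. M. Newman. Normal fluctuations and the FKG inequalities. Comm. Math. Phys. 74 (1980), 119--128.

\bibitem[PS26]{PS26} R. Panis, B. Schapira. On reversing the Simon--Lieb inequality in high-dimensional percolation, arXiv:2605.30299.

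\bibitem[P96]{P96} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. Probab. Theory Related Fields 104 (1996), 427--466.

\bibitem[S23]{S23} B. Schapira. Branching capacity of a random walk range, arXiv:2303.17830.

\bibitem[WJ24]{WJ24} K. J. Wiese, J. L. Jacobsen. The two upper critical dimensions of the Ising and Potts models, arXiv:2311.01529.

\end{thebibliography}
\end{document}
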